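\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Gap}{\mathrm{Gap}}
\newcommand{\Poi}{\mathrm{Poi}}
\newcommand{\La}{\Lambda}

\title{Greedy Two-Choice Allocation on the Cycle:\\ Localization and the Exponent of the Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study greedy allocation on the cycle with $n$ vertices, where each ball draws a uniformly random edge and joins its lighter endpoint. The long-run gap between the largest and smallest loads is conjectured to be of order $\sqrt n$, while the general bound of Peres, Talwar and Wieder gives $\mathcal O(n\log n)$. We prove the conjecture up to a polylogarithmic factor. After any number $m\ge n$ of balls, the expected gap lies between $cW$ and $(\log n)^{80}W$, where $W=\min\{(m/n)^{1/4},\sqrt n\}$. The process is stochastic gradient descent on the semi-dual of a transport problem. We show that its iterates stay in a box where neighbouring loads differ by a polylogarithmic amount, and that inside this box the noise supplies the contraction that the objective lacks.
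\end{abstract}

\section{Introduction}

Sending each ball to the lighter of two random bins is a basic load balancing rule \cite{abku}. It keeps the loads close together however many balls are thrown \cite{bcsv}. In the \emph{graphical} version, the two bins must be the endpoints of an edge of a given graph \cite{kp,ptw}. The quantity of interest is the \emph{gap}, the largest load minus the smallest.

Peres, Talwar and Wieder \cite{ptw} bounded the gap in terms of edge expansion. Their bound is $\mathcal O(\log n)$ on expanders but $\mathcal O(n\log n)$ on the cycle, and they left the true order on the cycle open. The conjectured answer is $\sqrt n$ \cite{ans,bf}. It is supported by simulations and by the analogy with Edwards--Wilkinson surface growth \cite{ew,family}, which also predicts a gap of order $(m/n)^{1/4}$ before equilibrium.

Better upper bounds have been obtained by changing the rule. Alistarh, Nadiradze and Sabour \cite{ans} proved $\mathcal O(\sqrt n\log n)$ when the two endpoints average their loads, which makes the dynamics linear. Bansal and Feldheim \cite{bf} reached a polylogarithmic gap with a non-greedy strategy that uses global information. For the greedy rule itself, we know of no earlier bound of the form $n^{1-\varepsilon}$. The difficulty is that greedy sees only the \emph{sign} of a load difference. Across an edge where the difference is large, one extra ball changes no decision, so perturbations need not spread.

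Our approach resembles the analysis of Stochastic Gradient Descent (SGD) for semi-discrete optimal transport by Genans, Godichon-Baggioni, Vialard and Wintenberger \cite{ggvw}. They first localize the dual potential in a box. They then show that a local non-degeneracy of the semi-dual becomes a uniform restricted strong convexity on that box. Greedy allocation is SGD on such a semi-dual, and we ask two analogous questions:\\
(i) Do the greedy iterates stay in a small box, although nothing projects them onto it?\\
(ii) Does the dynamics contract inside that box, although the objective is piecewise linear?

\textbf{Contributions.} We answer both questions positively. With high probability, neighbouring loads differ by a polylogarithmic amount throughout a polynomially long run (Theorem~\ref{th:box}). In this box, perturbations die out at the diffusive rate, up to logarithms (Lemma~\ref{lem:contr}). This gives our main result, the upper bound of Theorem~\ref{th:upper}. The lower bound (Theorem~\ref{th:lower}) is the easier half, and we include it to show that both exponents are exact. We do not remove the logarithmic factor between the two bounds. Table~\ref{tab} compares the results.

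\begin{table}[ht]
\centering
\caption{Gap on the cycle after $m\ge n$ balls, with $W=\min\{(m/n)^{1/4},\sqrt n\}$}
\label{tab}
\begin{tabular}{lll}
\toprule
\textbf{Rule} & \textbf{Bound} & \textbf{Reference}\\
\midrule
Averaging & $\mathcal O(\sqrt n\log n)$ & \cite{ans}\\
Non-greedy, global information & $(\log n)^{\mathcal O(1)}$ & \cite{bf}\\
Greedy & $\mathcal O(n\log n)$ & \cite{ptw}\\
Greedy & at most $(\log n)^{80}\,W$ & Theorem~\ref{th:upper}\\
Greedy & at least $c\,W$ & Theorem~\ref{th:lower}\\
\bottomrule
\end{tabular}
\end{table}

\section{Background}

\subsection{Greedy allocation on the cycle}

Vertices are indexed by $\ZZ/n\ZZ$, and edge $i$ joins $i$ to $i+1$. Each ball draws a uniform edge and goes to the endpoint with the smaller load. Ties are broken by a fair coin. We write $x^{[m]}$ for the loads after $m$ balls, with $x^{[0]}=0$, and $\Gap(x)=\max_i x_i-\min_i x_i$.

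It is convenient to let balls arrive at total rate $n$. Set $\eta_i=x_{i+1}-x_i$, and let $q(k)$ equal $1$, $\frac12$ or $0$ according to whether $k>0$, $k=0$ or $k<0$. In the resulting process $x(t)$, vertex $i$ receives a ball at rate
\begin{equation}\label{eq:rate}
r_i(x)=1+q(\eta_i)-q(\eta_{i-1})\in[0,2],\qquad\text{and}\qquad \sum_i r_i(x)=n .
\end{equation}
Thus $x(t)=x^{[N]}$, where $N\sim\Poi(nt)$ is independent of the discrete chain. The same rates define a dynamics on \emph{tilted} configurations $y\in\ZZ^{\ZZ}$ with $y_{i+n}=y_i+Kn$, in which a ball at $i$ raises all the sites $i+n\ZZ$.

\paragraph{The coupling.} Give each vertex a Poisson clock of rate $2$ with independent uniform marks in $[0,2]$. Vertex $i$ receives a ball when its clock rings with a mark below $r_i$. We run all copies of the process with the same clocks. This is the basic coupling of the misanthrope process formed by the gradients \cite{cocozza}. A \emph{disagreement} between two copies $x,\tilde x$ is a ring at which exactly one of them receives a ball. Their \emph{merging time} $\tau$ is the first time at which $z=\tilde x-x$ is a constant vector. After $\tau$, the vector $z$ no longer changes.

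\begin{lemma}[Properties of the coupling]\label{lem:coupling}\
\begin{enumerate}
\item[(a)] The order $\eta\le\tilde\eta$ is preserved, also when one copy is tilted.
\item[(b)] For untilted copies and an integer $D$, the bounds $0\le z\le D$ are preserved. The area $\sum_i z_i$ is a martingale, and its successive values at disagreements follow a simple random walk.
\item[(c)] If $z(0)=\delta_u$, then until $\tau$ the vector $z$ is the indicator of an arc. Each of its two boundary edges $e$ moves one step to the left, and one step to the right, at the same rate $|q(\tilde\eta_e)-q(\eta_e)|\le\frac12$.
\end{enumerate}
\end{lemma}

\subsection{Stochastic gradient descent on a semi-dual}

Consider transporting the uniform measure on edges to the uniform measure on vertices. The cost is $0$ from an edge to its endpoints and $+\infty$ otherwise. The convex semi-dual \cite{genevay,ggvw} is
\[
H(\mathbf g)=\frac1n\sum_i\max(g_i,g_{i+1})-\frac1n\sum_i g_i=\frac1{2n}\sum_i|g_{i+1}-g_i| .
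\]
An SGD step of size one draws an edge, lowers the larger of its two potentials by $1$, and adds $1/n$ to every coordinate. Hence $x^{[m]}=\frac mn\mathbf 1-\mathbf g^{[m]}$, and the gap measures the sup-norm distance from the iterate to the minimizers of $H$.

The theorems of \cite{ggvw} do not apply here. The step size is constant, there is no projection, and $H$ has no Hessian at its minimizers. Our argument has a similar two-step structure, but we prove each step by different means.

\section{Localizing the iterates}

Throughout, $n$ is large and $\La=\lceil(\log n)^2\rceil$. A quantity is \emph{negligible} if it is $\mathcal O(n^{-k})$ for every fixed $k$, uniformly in the other parameters. For instance, $e^{-c\La}$ is negligible.

\subsection{A first bound from convexity}

The usual one-step inequality for SGD gives a crude estimate that holds at all times.

\begin{lemma}[A priori bound]\label{lem:apriori}
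For every $m$, \ $\EE\exp\big(\Gap(x^{[m]})/(6n^{3/2})\big)\le16n^2$.
\end{lemma}

\subsection{A box of polylogarithmic size}

Our box constrains the gradient of the loads:
\[
\C=\{x:\ |x_{i+1}-x_i|\le M\text{ for all }i\},\qquad M=\La^{37}.
\]

\begin{theorem}[Localization]\label{th:box}
If $x(0)=0$, the probability that $x(t)\notin\C$ for some $t\le2n^7$ is negligible.
\end{theorem}

By Lemma~\ref{lem:coupling}(a), it suffices to bound the gradient of a steeper copy $y$ with polylogarithmic slope $K$. The steep copy is the easier one to analyse. View its loads $y_i$ as positions of particles on the height axis, as in the correspondence between zero-range and exclusion processes \cite{kipnis}. Where $y$ is nondecreasing, the particle density evolves exactly as for independent Poisson walkers. The only correction comes from edges with $y_{i+1}<y_i$, and such descents are short and rare when $K$ is large. A perturbation argument around the heat equation then keeps the density close to $1/K$, so no large hole can open between consecutive particles.

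\section{Convergence analysis inside the box}

\subsection{A restricted contraction property}

The objective $H$ responds to a perturbation only at edges that are nearly tied. Inside $\C$, the noise brings any given edge to a tie in time $\mathcal O(M^2)$. This yields a contraction on $\C$, which takes the place of the restricted strong convexity in \cite{ggvw}. Let $T_0=\La M^2=\La^{75}$, and let $\beta(x)$ be the probability that the process started at $x$ is outside $\C$ at some time in $[0,n^7]$.

\begin{lemma}[Restricted contraction]\label{lem:contr}
There is a negligible $\varepsilon_n$ such that the following holds for copies started at $x$ and $\tilde x$, and for $0<s\le n^7$.
\begin{enumerate}
\item[(a)] If $\tilde x=x+\delta_u$, then $\PP(\tau>s)\le C\sqrt{T_0/s}+\beta(x)+\varepsilon_n$.
\item[(b)] If $0\le\tilde x-x\le n^2$, then $\PP(\tau>n^7)\le\beta(x)+\varepsilon_n$.
\end{enumerate}
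\end{lemma}

Only the reference copy $x$ has to stay in the box. The proof uses the area between the copies, a standard device for monotone surface dynamics \cite{lrs}.

\subsection{Upper bound on the gap}

Part (a) bounds the influence of one ball on the loads at a later time. Summing squared influences controls the fluctuations; see \cite{chatterjee} for a related approach to growth models. Part (b) extends the estimate to arbitrarily long runs.

\begin{theorem}[Upper bound]\label{th:upper}
For $n$ large enough and every $m\ge n$, with $W=\min\{(m/n)^{1/4},\sqrt n\}$,
\[
\EE\,\Gap(x^{[m]})\le(\log n)^{80}\,W .
\]
Moreover, $\PP\big(\Gap(x^{[m]})>(\log n)^{80}W\big)$ is negligible, uniformly in $m$.
\end{theorem}

\section{Optimality of the exponents}

By Lemma~\ref{lem:coupling}(c), a perturbation spreads at most diffusively. The noise received by an arc of length $w$ therefore persists for a time of order $w^2$.

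\begin{theorem}[Lower bound]\label{th:lower}
There is an absolute constant $c>0$ such that, for $n$ large enough and every $m\ge n$,
\[
\EE\,\Gap(x^{[m]})\ge c\min\{(m/n)^{1/4},\sqrt n\}.
\]
\end{theorem}

In particular, the expected gap is $n^{1/2+o(1)}$, uniformly over $m\ge n^3$.

\section{Conclusion and Discussion}

We determined the gap of greedy allocation on the cycle up to a polylogarithmic factor, both before and after equilibrium. The proof confines the iterates to a box and then uses a contraction that holds uniformly on it.

\paragraph{Future directions.} We have not optimized the exponent $80$. Removing the logarithms entirely would require showing that the boundaries of a perturbation see gradients of constant size on average, which a uniform box cannot give. Higher-dimensional tori are also left open, since Lemma~\ref{lem:coupling}(a) is one-dimensional.

\appendix
\section*{Appendix}

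\paragraph{Notations.}
\begin{itemize}
\item $C,c$ are positive absolute constants, and $u\lesssim v$ means $u\le Cv$.
\item $u^-=\max(-u,0)$ and $\nabla f(j)=f(j+1)-f(j)$. Distances to sets are Euclidean.
\item $L$ is the generator of the process under consideration, and $\langle\M\rangle$ is the predictable quadratic variation of a martingale $\M$.
\item $p_\theta(j)=\PP(\Poi(\theta)=j)$ for $j\in\ZZ$.
\end{itemize}

\section{Properties of the coupling}

\begin{proof}[Proof of Lemma~\ref{lem:coupling}]
Put $d_e=q(\tilde\eta_e)-q(\eta_e)$. By \eqref{eq:rate},
\begin{equation}\label{eq:d}
r_i(\tilde x)-r_i(x)=d_i-d_{i-1},
\end{equation}
and disagreements at $i$ occur at rate $|d_i-d_{i-1}|$.

(a) Here $d\ge0$. A ball at $i$ in $x$ alone can break the order only if $\eta_{i-1}=\tilde\eta_{i-1}$. In that case $d_{i-1}=0$, so $r_i(\tilde x)\ge r_i(x)$ and $\tilde x$ receives the ball too. A ball in $\tilde x$ alone can break the order only if $\eta_i=\tilde\eta_i$. In that case $r_i(\tilde x)\le r_i(x)$, so $x$ receives it too.

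(b) If $z\ge0$ and $z_i=0$, then $d_i\ge0\ge d_{i-1}$, so $z_i$ cannot decrease. Adding a constant commutes with the dynamics, so the same argument applies to $D-z$. The differences \eqref{eq:d} sum to zero. Hence the area jumps by $+1$ and by $-1$ at equal rates.

(c) By (b), $z$ takes values in $\{0,1\}$. If $z$ is the indicator of an arc, then $d$ vanishes off the two boundary edges. It lies in $[0,\frac12]$ on the left one and in $[-\frac12,0]$ on the right one. So each endpoint of a boundary edge $e$ disagrees at rate $|d_e|$, and the rates add at a vertex touching both boundary edges. A disagreement flips $z$ at that vertex, which moves the boundary across it.
\end{proof}

\section{Proof of Theorem~\ref{th:box}: localization}

\subsection{The steep copy}

Set
\[
T=\La^{32},\qquad K=\La^{34},\qquad \ell=\La^{36},\qquad t_k=kT .
\]
Let $y$ be the tilted process started from $y_i=Ki$, and let $\zeta_i=y_{i+1}-y_i$. Define the smoothed density of heights by
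\[
\rho(h)=\sum_{i\in\ZZ}p_{\ell^2}(h-y_i),\qquad h\in\ZZ .
\]
It is periodic with period $Kn$. We call a state \emph{regular} if
\begin{itemize}
\item[(R1)] $|\rho(h)-1/K|\le1/(2K)$ for all $h$;
\item[(R2)] $y_i-y_j\le\La^6$ for all $i<j$.
\end{itemize}
We call the window $[t_k,t_{k+1}]$ \emph{quiet} if
\begin{itemize}
\item[(Q1)] no clock rings more than $3T$ times in it;
\item[(Q2)] $y_i-y_j\le2\La^8$ for all $i<j$ throughout the window, and (R2) holds at $t_{k+1}$;
\item[(Q3)] $\int_{t_k}^{t_{k+1}}\zeta_i^-\,ds\le T/\La$ for every $i$.
\end{itemize}
By Stirling's formula, $p_{\ell^2}(j)\ge c/\ell$ for $\ell^2\le j\le\ell^2+\ell$. Hence (R1) implies
\begin{equation}\label{eq:count}
\#\{i\in\ZZ:\ h\le y_i\le h+\ell\}\lesssim\ell/K=\La^2\qquad\text{for all }h .
\end{equation}

\subsection{Descents are short and rare}

\begin{lemma}\label{lem:quiet}
Given a regular state at time $t_k$, the window $[t_k,t_{k+1}]$ is quiet except with negligible probability.
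\end{lemma}

\begin{proof}
Shift time so that $t_k=0$. Condition (Q1) fails with probability at most $ne^{-cT}$.

\textbf{Decomposition into blocks.} Call an edge $i$ an \emph{anchor} if $\zeta_i(0)\ge\La^{33}$, and let $B=\La^3$. Any $B$ consecutive edges contain an anchor. Otherwise, by (R2), they would all satisfy $|\zeta_i|\le\La^{33}$. Their $B+1$ endpoints would then have heights in an interval of length $\ell$, contradicting \eqref{eq:count}. So the anchors cut $\ZZ$ into blocks of at most $B$ vertices.

Under (Q1), every anchor keeps $\zeta_i\ge\La^{33}/2$ during the window. Each block then coincides with the following \emph{isolated} process, driven by the same clocks. Label its vertices $1,\dots,b$. Put $v_i=1-\operatorname{sign}(\zeta_i)$ for $1\le i<b$, and $v_0=v_b=0$. The rates are
\[
r_i=1+\tfrac12(v_{i-1}-v_i),\qquad\text{with}\quad\sum_{i=1}^b r_i=b .
\]
We analyse one isolated block. A union bound over the at most $n$ blocks in a period then covers all of them.

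\textbf{A drift inequality.} For $A\ge0$, let $G_A(y)$ be the distance from $y$ to the convex set
\[
\{w\in\mathbb R^b:\ w_{i+1}-w_i\ge A\text{ for all }i<b\},
\]
and let $w$ be the projection of $y$ onto it. This set is invariant under adding constants, so $\sum_i(y_i-w_i)=0$. Also, $G_A(y+\delta_i)^2\le G_A(y)^2+2(y_i-w_i)+1$. Write $\Phi=\sum_{i<b}\zeta_i^-$, and note that $v_i\zeta_i=-2\zeta_i^-$. Summation by parts gives
\begin{equation}\label{eq:drift}
LG_A^2\le b+\sum_{i<b}v_i\big(\zeta_i-(w_{i+1}-w_i)\big)\le B-2\Phi-A\sum_{i<b}v_i .
\end{equation}

\textbf{Descents are short.} Take $A=0$. Adding the partial sums of $\zeta^-$ to $y$ makes it nondecreasing, so $G_0\le\sqrt B\,\Phi$. By \eqref{eq:drift}, Lemma~\ref{lem:hajek} applies to $G_0$, with $1/\lambda=4\La^{4.5}$. Comparing $y$ with its running maximum and using (R2) gives $G_0(y(0))\le\sqrt B\La^6=\La^{7.5}$. Therefore, except with negligible probability,
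\begin{equation}\label{eq:G0}
\sup_{s\le T}G_0(y(s))\le\La^8\qquad\text{and}\qquad G_0(y(T))\le\La^6/2 .
\end{equation}
Within a block, $y_i-y_j\le\sqrt2\,G_0$ for $i<j$. This proves (Q2) for pairs in the same block. For $i<j$ in different blocks, each intervening anchor gains at least $\La^{33}/2$, while each block loses at most $2\La^8$. Hence $y_j\ge y_i$.

\textbf{Descents are rare.} Take $A=\La^{13}$, and stop the process when $G_0$ exceeds $\La^8$. Up to that time, $G_A\le G_0+B^{3/2}A\lesssim\La^{17.5}$. The martingale part of $G_A^2$ thus has jumps $\lesssim\La^{17.5}$, and its predictable quadratic variation is $\lesssim BT\La^{35}=\La^{70}$. By Lemma~\ref{lem:mart}, it stays below $\La^{35.5}$ except with negligible probability. On this event and \eqref{eq:G0}, integrating \eqref{eq:drift} gives
\[
A\int_0^T\sum_{i<b}v_i\,ds\le G_A(y(0))^2+BT+\La^{35.5}\lesssim\La^{35.5}.
\]
We have $v_i=2$ when $\zeta_i<0$, so \eqref{eq:G0} gives $\zeta_i^-\le\La^8v_i$. Hence $\int_0^T\Phi\,ds\lesssim\La^{30.5}$, which is at most $T/\La=\La^{31}$ for large $n$. This proves (Q3).
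\end{proof}

\subsection{The density stays close to $1/K$}

\begin{lemma}\label{lem:density}
Let $t_k\le3n^7$. Let $E_k$ be the event that, for every $l<k$, the state at $t_l$ is regular and $[t_l,t_{l+1}]$ is quiet. The probability that $E_k$ holds and (R1) fails at $t_k$ is negligible.
\end{lemma}

\begin{proof}
By periodicity and a union bound, it suffices to treat one height $h$. For $0\le s\le t_k$ and $j\in\ZZ/Kn\ZZ$, set
\[
\theta(s)=\ell^2+t_k-s,\qquad f_s(j)=\PP\big(j+\Poi(\theta(s))\equiv h \bmod Kn\big),\qquad Y_s=\sum_{i=1}^nf_s(y_i(s)).
\]
Then $\partial_sf_s=-\nabla f_s$, and $Y_{t_k}$ is the value of $\rho(h)$ at time $t_k$. Edge $i$ raises the smaller of $y_i,y_{i+1}$ at rate one. Hence
\begin{equation}\label{eq:duhamel}
Y_{t_k}=Y_0+\M_{t_k}+\int_0^{t_k}\sum_{i=1}^n\Big[\nabla f_s\big(\min(y_i,y_{i+1})\big)-\nabla f_s(y_i)\Big]ds ,
\end{equation}
where $\M$ is a martingale with jumps $\nabla f_s(y_i)$. The bracket vanishes unless $\zeta_i<0$.

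\textbf{Kernel estimates.} Fix $l<k$ and write $\theta_l=\theta(t_l)$. On $E_k$, the state at $t_l$ satisfies \eqref{eq:count}. For any function $g$ on $\ZZ/Kn\ZZ$, the maximum of $|g|$ on an arc is at most its mean on the arc plus its variation there. Therefore
\begin{equation}\label{eq:sampling}
\sum_{i=1}^n\ \max_{|j-y_i(t_l)|\le\ell}|g(j)|\lesssim\frac{\|g\|_1+\ell\|\nabla g\|_1}{K}.
\end{equation}
For $\alpha\in\{1,2\}$, let $\Gamma_\alpha(i)$ be the supremum of $|\nabla^\alpha f_s(j)|$ over $s\in[t_l,t_{l+1}]$ and $|j-y_i(t_l)|\le\ell$. In this window,
\[
|\nabla^\alpha f_s|\le|\nabla^\alpha f_{t_l}|+\int_{t_l}^{t_{l+1}}|\nabla^{\alpha+1}f_{s'}|\,ds' .
\]
Also $\theta(s)\ge\theta_l/2$ and $T\le\ell\le\sqrt{\theta(s)}$. Applying \eqref{eq:sampling} and Lemma~\ref{lem:kernel} to each term gives
\begin{equation}\label{eq:Gamma}
\sum_{i=1}^n\Gamma_\alpha(i)\lesssim\theta_l^{-\alpha/2}/K .
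\end{equation}

$\bullet$ \textbf{Initial term.} Since $f_0$ sums to one and $y_i(0)=Ki$, we have $|Y_0-1/K|\le\|\nabla f_0\|_1\le1/\ell=o(1/K)$.

$\bullet$ \textbf{Integral term.} Suppose $\zeta_i(s)<0$ at a time $s$ in window $l$. By (Q1) and (Q2), both $y_i(s)$ and $y_{i+1}(s)$ are within $\ell$ of $y_i(t_l)$. So the bracket in \eqref{eq:duhamel} is at most $\zeta_i^-\,\Gamma_2(i)$ in absolute value. By (Q3) and \eqref{eq:Gamma}, the absolute value of the integral on $E_k$ is
\[
\lesssim\sum_{l<k}\frac{T}{\La}\cdot\frac1{K\theta_l}\lesssim\frac{\log n}{\La K}=o(1/K).
\]

$\bullet$ \textbf{Martingale term.} By Lemma~\ref{lem:kernel}, the jumps of $\M$ are at most $2/\theta(s)\le2/\ell^2$. On $E_k$, (Q1) and \eqref{eq:Gamma} give
\[
\langle\M\rangle_{t_k}\le2\int_0^{t_k}\|\nabla f_s\|_\infty\sum_{i=1}^n|\nabla f_s(y_i)|\,ds\lesssim\sum_{l<k}\frac{T}{K\theta_l^{3/2}}\lesssim\frac1{K\ell}=\frac1{K^2\La^2}.
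\]
By Lemma~\ref{lem:mart}, $\PP\big(E_k,\ |\M_{t_k}|\ge1/(4K)\big)\le2e^{-c\La^2}$. Together, the three estimates prove the lemma.
\end{proof}

\subsection{Conclusion of the proof}

The initial state is regular, by the estimate of the initial term with $k=0$. Apply Lemmas~\ref{lem:quiet} and~\ref{lem:density} at the first index where regularity or quietness fails, and take a union bound over that index. Except with negligible probability, every $t_k\le2n^7$ has a regular state and starts a quiet window.

We claim that a regular state has $\zeta_e\le M/2=\La\ell/2$ for all $e$. Suppose this fails at $e$. By (R2), we have $y_i\le y_e+\La^6$ for $i\le e$, and $y_i\ge y_{e+1}-\La^6$ for $i>e$. So some integer $j_0$ is at distance at least $\La\ell/5$ from every $y_i$. Take $h=j_0+\ell^2$.

The function $p_{\ell^2}$ is nondecreasing up to $\ell^2$ and decreasing afterwards. Hence $p_{\ell^2}(h-y_i)$ is at most the mean of $p_{\ell^2}$ over the $\ell$ integers next to $h-y_i$ on the side of $\ell^2$. By \eqref{eq:count}, each integer occurs in $\lesssim\ell/K$ of these means. Chebyshev's inequality gives
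\[
\rho(h)\lesssim\frac1K\,\PP\big(|\Poi(\ell^2)-\ell^2|\ge\La\ell/6\big)\lesssim\frac1{K\La^2},
\]
which contradicts (R1). This proves the claim.

By (Q1), we get $\zeta_e(t)\le M/2+3T\le M$ for all $e$ and all $t\le2n^7$. Since $\eta(0)=0\le\zeta(0)$, Lemma~\ref{lem:coupling}(a) gives $\eta_e(t)\le M$. Reflecting the cycle preserves the law of $x$ and changes the sign of the gradients. So the bound $\eta_e(t)\ge-M$ also fails only with negligible probability. \qed

\section{Proofs of the upper bounds}

\subsection{Proof of Lemma~\ref{lem:apriori}}

Let $G$ be the distance from $x$ to the constant vectors, so that $\Gap/\sqrt2\le G\le\sqrt n\,\Gap$. Summation by parts in \eqref{eq:rate} gives
\[
LG^2\le n-\sum_i|\eta_i|\le n-2\,\Gap\le n-2G/\sqrt n .
\]
Apply Lemma~\ref{lem:hajek} with $B=n$. The discrete chain has transition operator $I+L/n$, so $u_m=\EE e^{\lambda G(x^{[m]})}$ satisfies
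\[
u_{m+1}\le\Big(1-\frac1{16n^3}\Big)u_m+\frac1n .
\]
Since $u_0=1$, we get $u_m\le16n^2$ for all $m$. Finally, $\lambda G\ge\Gap/(6n^{3/2})$. \qed

\subsection{Proof of Lemma~\ref{lem:contr}}

Let $\xi$ be the first time at which $x(t)\notin\C$.

\textbf{Every edge reaches a tie.} While $\eta_e>0$, it decreases at rate $r_e\ge1$ and increases at rate $r_{e+1}\le1$. Hence $L(M+1-\eta_e)^2\ge2$ when $1\le\eta_e\le M$. The negative case is symmetric. By optional stopping, from any state of $\C$, the expected time until $\eta_e=0$ or $x$ leaves $\C$ is at most $(M+1)^2/2$.

\textbf{A tie produces a disagreement.} Consider a time before $\xi\wedge\tau$, and choose $e$ with $\tilde\eta_e\ne\eta_e$. The vector $\tilde\eta-\eta$ does not change until the next disagreement. Suppose that $\eta_e$ reaches $0$ before then. At that moment $|d_e|=\frac12$.

Since $\tilde\eta-\eta$ sums to zero, it has the opposite sign at some other edge $e'$, and so $d_ed_{e'}\le0$. By \eqref{eq:d}, the total rate of disagreements is $\sum_i|d_i-d_{i-1}|\ge1$. This remains true until there is a disagreement or $\eta_e$ changes, and $\eta_e$ changes at rate at most $4$. So a disagreement occurs within one unit of time with probability at least an absolute constant.

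Combining the two steps, with conditional probability at least $c$ there is a disagreement or an exit from $\C$ within time $(M+1)^2+1$. We iterate this bound and take a union bound over intervals. Except with negligible probability, every interval $[jT_0,(j+1)T_0]\subset[0,n^7]$ that ends before $\xi\wedge\tau$ contains a disagreement.

\textbf{Conclusion.} Suppose $0\le z(0)\le D$. Before $\tau$, the area lies in $(0,nD)$. By Lemma~\ref{lem:coupling}(b),
\[
\PP(\tau>s)\le\PP\big(\text{the random walk stays in $(0,nD)$ for $\lfloor s/T_0\rfloor$ steps}\big)+\beta(x)+\varepsilon_n .
\]
In (a), the walk starts at $1$, and it stays positive for $k$ steps with probability $\lesssim(k+1)^{-1/2}$. In (b), $nD=n^3$, and the walk exits within each run of $n^6$ steps with probability at least $\frac12$. It takes $\lfloor n^7/T_0\rfloor$ steps, so its survival probability is negligible. \qed

\subsection{Proof of Theorem~\ref{th:upper}}

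\textbf{Continuous time.} Fix $1\le t\le n^7$ and a vertex $a$. Put $W_t=\min\{t^{1/4},\sqrt n\}$ and $F(x)=x_a-\frac1n\sum_ix_i$. By rotation invariance, $\EE F(x(t))=0$.

Let $\M_s$ be the conditional expectation of $F(x(t))$ given the path up to time $s$. If a ball arrives at $u$ at time $t-s$, when the state is $x$, then $\M$ jumps by
\[
g_s(x,u)=\EE F(z(s))=\PP(z_a(s)=1)-\tfrac1n .
\]
Here $z$ is the difference of the copies started at $x+\delta_u$ and $x$, and we used that the area has mean one. Since $F(z)=0$ after merging, Lemma~\ref{lem:contr}(a) gives
\begin{equation}\label{eq:infl}
|g_s(x,u)|\le\PP(\tau>s)\lesssim\min\{1,\sqrt{T_0/s}\}+\beta(x)+\varepsilon_n .
\end{equation}

If $z_a(s)=1$, then a boundary of the arc has travelled at least the distance from $u$ to $a$. By Lemma~\ref{lem:coupling}(c), each boundary, lifted to $\ZZ$, is a martingale with unit jumps and predictable quadratic variation at most $s$. Lemma~\ref{lem:mart} then gives $|g_s(x,u)|\le2/n$ whenever that distance exceeds $\La(1+\sqrt s)$.

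For $s\le n^2$ we use this bound for distant $u$, and \eqref{eq:infl} for the others. For $s>n^2$ we use \eqref{eq:infl} for all $u$. Since $r_u\le2$,
\begin{align*}
\langle\M\rangle_t&=\int_0^t\sum_ur_u(x(t-s))\,g_s(x(t-s),u)^2\,ds\\
&\lesssim\int_0^{t\wedge n^2}\Big[\La(1+\sqrt s)\min\Big\{1,\frac{T_0}s\Big\}+\frac1n\Big]ds+\int_{t\wedge n^2}^{t}\frac{nT_0}{s}\,ds+n\int_0^t\beta(x(s))\,ds+1\\
&\lesssim\La T_0W_t^2+n\int_0^t\beta(x(s))\,ds .
\end{align*}
By the Markov property and Theorem~\ref{th:box}, $\EE\beta(x(s))$ is negligible, uniformly in $s\le n^7$. So the last term exceeds $1$ only with negligible probability. Otherwise, $\langle\M\rangle_t\lesssim\La^{76}W_t^2$. The jumps of $\M$ are at most $1$. Lemma~\ref{lem:mart} and a union bound over $a$ show that
\begin{equation}\label{eq:cont}
\PP\big(\Gap(x(t))>2\La^{39}W_t\big)\text{ is negligible, uniformly for }1\le t\le n^7 .
\end{equation}

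\textbf{A fixed number of balls.} For $n\le m\le n^8$, apply \eqref{eq:cont} with $t=m/n$ and condition on exactly $m$ arrivals. This event has probability $\gtrsim n^{-4}$. Hence $\PP(\Gap(x^{[m]})>2\La^{39}W)$ is negligible.

Now let $m>n^8$. By Lemma~\ref{lem:apriori}, $\Gap(x^{[m-n^8]})\le n^2$ except with negligible probability. Start $\tilde x$ from this state, shifted to have minimum zero, and couple it with a copy $x$ started from $0$. By Lemma~\ref{lem:contr}(b) and Theorem~\ref{th:box}, the two copies have the same gap at time $n^7$, except with negligible probability. Thus \eqref{eq:cont} holds for $\tilde x(n^7)$. Conditioning on exactly $n^8$ arrivals in $\tilde x$ gives the same conclusion as before.

Finally, $2\La^{39}\le\frac12(\log n)^{80}$ for large $n$. By Lemma~\ref{lem:apriori} and the Cauchy--Schwarz inequality, the exceptional event contributes $o(1)$ to the expectation. \qed

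\section{Proof of Theorem~\ref{th:lower}: lower bound}

Let $c_0\le1$ be a small absolute constant, chosen below. Let $w$ be the largest integer with $w\le n/4$ and $c_0w^2\le m/n$. It suffices to prove $\EE\,\Gap(x^{[m]})\gtrsim\sqrt w$.

A zero gap requires the last ball to reach the unique lightest vertex, which has probability at most $2/n$. This settles the case of bounded $w$, so we assume that $w$ is large.

Let $\varphi$ be piecewise linear, with values $0,1,0,-1,0$ at $0,w,2w,3w,4w$, and zero on the rest of the cycle. Put $F(x)=\sum_i\varphi_ix_i$. Since $\varphi$ sums to zero, $|F(x)|\lesssim w\,\Gap(x)$.

\textbf{The influence of a ball persists.} Start two copies from any $x$ and $x+\delta_u$, and set $g_s(x,u)=\EE F(z(s))$. The area has mean one, so $|g_s|\le1$. By \eqref{eq:d}, the drift of $F(z)$ is $-\sum_ed_e\nabla\varphi(e)$. Its absolute value is at most $1/w$ times the rate of disagreements.

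Let $N_s$ be the number of disagreements up to time $s$. It is dominated by $\Poi(2s)$. It is also at most the hitting time $\tau_0$ of zero by a simple random walk started at $1$. With $k=\lceil4s\rceil$,
\[
\EE N_s\le\EE\min(\tau_0,k)+\EE\max(\Poi(2s)-k,0)\lesssim1+\sqrt s .
\]
Thus $|g_s(x,u)-\varphi_u|\lesssim(1+\sqrt s)/w$. For $c_0$ small and $w$ large, this difference is at most $\frac14$ whenever $s\le c_0w^2$. Hence $g_s(x,u)\ge\frac14$ on an arc $I$ of $w$ vertices where $\varphi\ge\frac12$.

\textbf{Fluctuations of $F$.} Let $m_1=\lfloor c_0w^2n\rfloor$ and $t=m_1/n$. Condition on $x^{[m-m_1]}$, and run the continuous process from this state for time $t$. Let $\M$ be the centred martingale of conditional expectations of $F(x(t))$. Its jumps are values of $g$.

By \eqref{eq:rate}, $\sum_{u\in I}r_u\ge w-1$. Therefore, almost surely,
\[
\langle\M\rangle_t\ge V:=t(w-1)/16\gtrsim w^3 .
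\]
Let $\sigma$ be the time at which the continuous process $\langle\M\rangle$ reaches $V$. Then $\EE\M_\sigma^2=V$, and Lemma~\ref{lem:mart} gives $\EE\M_\sigma^4\lesssim V^2$. By H\"older's inequality,
\[
2\,\EE|F(x(t))|\ge\EE|\M_t|\ge\EE|\M_\sigma|\ge\frac{(\EE\M_\sigma^2)^{3/2}}{(\EE\M_\sigma^4)^{1/2}}\gtrsim w^{3/2}.
\]

\textbf{A fixed number of balls.} We have $x(t)=x^{[m-m_1+N]}$, where $N\sim\Poi(m_1)$ is independent of the discrete chain. One step of that chain changes $F$ by an amount with conditional mean $\mathcal O(1/n)$ and conditional second moment $\mathcal O(w/n)$. Since $\EE|N-m_1|\le w\sqrt n$,
\[
\EE\big|F(x(t))-F(x^{[m]})\big|\lesssim\frac{w\sqrt n}{n}+\Big(\frac wn\cdot w\sqrt n\Big)^{1/2}\lesssim wn^{-1/4}.
\]
For large $n$ we obtain $\EE|F(x^{[m]})|\gtrsim w^{3/2}$, and so $\EE\,\Gap(x^{[m]})\gtrsim\sqrt w$. \qed

\section{Technical Lemmas}

The first lemma recalls the inequalities of Freedman \cite{freedman,vdg} and Burkholder \cite{burk}, in their continuous-time form.

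\begin{lemma}\label{lem:mart}
Let $\M$ be a square-integrable martingale with $\M_0=0$ and jumps at most $J$ in absolute value. For all $u,V>0$,
\[
\PP\Big(\sup_{s\le t}|\M_s|\ge u,\ \langle\M\rangle_t\le V\Big)\le2\exp\Big(-\frac{u^2}{2V+Ju}\Big),
\qquad
\EE\M_t^4\lesssim\EE\langle\M\rangle_t^2+J^4 .
\]
\end{lemma}

The second is a drift estimate in the style of \cite{hajek}.

\begin{lemma}\label{lem:hajek}
Consider a Markov jump process with total rate at most $B$, where $B\ge1$. Let $G\ge0$ be a function of the state that changes by at most $1$ at each jump and satisfies $LG^2\le B-2G/\sqrt B$. With $\lambda=1/(4B^{3/2})$, we have $Le^{\lambda G}\le1-e^{\lambda G}/(16B^2)$. Consequently, writing $G(t)$ for the value at time $t$,
\[
\EE e^{\lambda G(t)}\le e^{\lambda G(0)-t/(16B^2)}+16B^2,
\qquad
\PP\Big(\sup_{s\le t}G(s)\ge u\Big)\le\big(e^{\lambda G(0)}+t\big)e^{-\lambda u}.
\]
\end{lemma}

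\begin{proof}
If $G\ge B^{3/2}$, then $LG\le LG^2/(2G)\le-1/(2\sqrt B)$. Since $e^u\le1+u+u^2$ for $|u|\le1$,
\[
Le^{\lambda G}\le e^{\lambda G}(\lambda LG+\lambda^2B)\le-e^{\lambda G}/(16B^2).
\]
If $G<B^{3/2}$, then $e^{\lambda G}\le e^{1/4}$ and $Le^{\lambda G}\le2\lambda Be^{1/4}\le e^{1/4}/2$, which gives the claim in this case too. The moment bound follows from Gr\"onwall's lemma. The maximal bound follows because $e^{\lambda G(s)}+t-s$ is a nonnegative supermartingale on $[0,t]$.
\end{proof}

\begin{lemma}\label{lem:kernel}
Let $f(j)=\PP(j+\Poi(\theta)\equiv h\bmod Q)$ for $j\in\ZZ/Q\ZZ$. Then $\|\nabla^\alpha f\|_1\le(\alpha/\theta)^{\alpha/2}$ for every integer $\alpha\ge1$, and $\|\nabla f\|_\infty\le2/\theta$.
\end{lemma}

\begin{proof}
We have $p_\theta(j-1)-p_\theta(j)=p_\theta(j)(j/\theta-1)$. Hence $\|\nabla p_\theta\|_1=\EE|\Poi(\theta)/\theta-1|\le\theta^{-1/2}$. Write $p_\theta$ as the convolution of $\alpha$ copies of $p_{\theta/\alpha}$, and apply one difference to each factor. Reflection and periodization do not increase the $\ell^1$ norm, which proves the first bound. Finally, $\nabla f$ sums to zero, so $\|\nabla f\|_\infty\le\|\nabla^2f\|_1\le2/\theta$.
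\end{proof}

\end{document}
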